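\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Rc}{\mathcal R}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{The Phase Transition of Edge-Reinforced Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the edge-reinforced random walk (ERRW) on any graph is transient as soon as the effective resistances to infinity, computed from the initial weights, have supremum less than $1/4$. A slightly finer criterion shows that the walk with all initial weights equal to $1$ is transient on $\Z^d$ for every $d\ge3$. We prove that the critical weight of $\Z^d$ is asymptotic to $\sqrt\pi/(\Gamma(1/4)^2d)$ as $d\to\infty$. In dimension two, by contrast, we show that the walk is exponentially localised for every constant weight.
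\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting and main results.}
Let $(V,E)$ be an infinite, connected, locally finite graph without loops, with initial weights $a_e>0$ on its edges. At each step the Edge-Reinforced Random Walk (ERRW) of Coppersmith and Diaconis \cite{CD} leaves its position along an edge $e$, chosen with probability proportional to $a_e$ plus the number of earlier crossings of $e$. We call it transient if a.s.\ it visits each vertex finitely often.

Pemantle \cite{Pe} found the phase transition on trees. On graphs of bounded degree the walk is positive recurrent for small weights \cite{ST,ACK}. Transience for large weights was proved on non-amenable graphs by Angel, Crawford and Kozma \cite{ACK}, and on $\Z^d$, $d\ge3$, by Disertori, Sabot and Tarr\`es \cite{DST}. The latter proof adapts the multiscale analysis of \cite{DSZ} and gives no numerical threshold; see \cite{DMR} for related long-range results. Poudevigne \cite{Po} showed that the probability of transience increases with the weights, and that on $\Z^d$, $d\ge3$, there is a critical value $a_c(d)\in(0,\infty)$: the walk with constant weight $a$ is recurrent for $a<a_c(d)$ and transient for $a>a_c(d)$. On $\Z^2$ the walk is recurrent \cite{SZ} and its environment decays at least polynomially \cite{MR,Sa,KP}.

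The purpose of this paper is to determine on which graphs, and from which weight on, the walk is transient. Fix finite connected sets $V_n\uparrow V$; on $\Z^d$ take $V_n=[-n,n]^d$. Merge $V\setminus V_n$ into one vertex $\partial$, and let $R_n$ be the effective resistance in the resulting graph for the conductances $a_e$. Set
$$R=\sup_{n,\,x}R_n(x,\partial),\qquad R'=\sup_{n,\,i\sim j}R_n(i,j).$$
Thus $R$ is the supremum of the resistances from a vertex to infinity, and $R'\le2R$ by the triangle inequality.

\begin{theorem}\label{thm:crit}
If $3R+R'/2<1$, and in particular if $R<1/4$, then the ERRW is transient.
\end{theorem}

\begin{corollary}\label{cor}
{\bf(i)} On $\Z^d$, $d\ge3$, the ERRW is transient if $a_e\ge0.925$ for all $e$. This includes the classical case $a_e\equiv1$.

{\bf(ii)} On a quasi-transitive graph, the ERRW is transient for large constant weights if and only if simple random walk is transient.
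\end{corollary}

Theorem \ref{thm:crit} needs no bound on the degrees or on individual weights. Some uniformity is necessary, since there are transient trees on which the ERRW is recurrent for every constant weight \cite{ACK}. On $\Z^d$ the theorem gives $a_c(d)=O(1/d)$, and the next result identifies the constant.

\begin{theorem}\label{thm:asym}
We have
$$\lim_{d\to\infty}d\,a_c(d)=\frac{\sqrt\pi}{\Gamma(1/4)^2}=0.1348\ldots$$
\end{theorem}

Finally, the restriction $d\ge3$ is necessary in a strong sense. The possibility of a Kosterlitz--Thouless transition on $\Z^2$ is raised in \cite{ACK}, and exponential localisation of the closely related jump process is conjectured in \cite{BLPS}.

\begin{theorem}\label{thm:2d}
On $\Z^2$, for every constant weight $a>0$, the ERRW is a mixture of reversible Markov chains whose conductances a.s.\ decay exponentially. In particular these chains are positive recurrent.
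\end{theorem}

We do not claim that $1/4$ or $0.925$ is optimal, and we do not determine $a_c(d)$ for fixed $d$.

The proofs use the random Schr\"odinger operator of Sabot, Tarr\`es and Zeng \cite{STZ,SZ}, which we now recall. A \emph{network} is a finite set $\La$ with symmetric weights $W_{ij}\ge0$ ($i\ne j$) and pinnings $\eta_i\ge0$. We view $\eta_i$ as the weight of an edge from $i$ to $\partial$, and require that the edges of positive weight connect every vertex to $\partial$. Let $H$ be the matrix with off-diagonal entries $-W_{ij}$ whose diagonal has the probability density
\begin{equation}\label{nu}
\frac{\one_{H>0}}{\sqrt{(2\pi)^{|\La|}\det H}}
\exp\Big(-\tfrac12\langle1,H1\rangle-\tfrac12\langle\eta,H^{-1}\eta\rangle+\langle\eta,1\rangle\Big).
\end{equation}
The \emph{Green function} and the \emph{field} of the network are $G=H^{-1}$ and $\psi=G\eta$, with $\psi_\partial=1$. For $U\subset\La$ let $G^U=(H_{UU})^{-1}$. Its entries are nonnegative and increase with $U$.

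\begin{theorem}[{\cite[Lemma 5]{SZ}, \cite{LW}}]\label{thm:schur}
Let $\La=U\sqcup U'$. Then $H_{UU}$ has the law \eqref{nu} with weights $W_{UU}$ and pinnings $\eta_U+W_{UU'}1$. Given $H_{UU}$, the pair $(G_{U'U'},\psi_{U'})$ is distributed as the Green function and field of the network on $U'$ with off-diagonal weights and pinnings
$$W_{U'U'}+W_{U'U}G^UW_{UU'}\qquad\text{and}\qquad\eta_{U'}+W_{U'U}G^U\eta_U .$$
\end{theorem}

\begin{theorem}[{Poudevigne \cite[Theorem 6]{Po}}]\label{thm:mono}
If $f$ is convex and $\lambda\in[0,\infty)^\La$, then $\E f(\langle\lambda,\psi\rangle)$ is nonincreasing in each weight and each pinning.
\end{theorem}

Given weights $(W_e)_{e\in E}$, let $G^{(n)}$ and $\psi^{(n)}$ refer to the network on $V_n$ with $V\setminus V_n$ merged into $\partial$.

\begin{theorem}[{\cite[Theorem 1]{ST}, \cite[Theorem 1]{SZ}, \cite[Theorem 4]{Po}}]\label{thm:rep}
These networks can be coupled so that $\psi^{(n)}$ is a martingale, with limit $\psi^{(\infty)}$, and $G^{(n)}$ increases to a finite limit $\hat G$. If the conductances $W$ are recurrent, then $\psi^{(\infty)}=0$ a.s.

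If the $W_e$ are independent $\mathrm{Gamma}(a_e,1)$ variables, then the ERRW started at $x$ is a mixture of Markov chains which are transient on $\{\psi^{(\infty)}_x>0\}$. On the complement they are recurrent, with conductances $W_{ij}\hat G(x,i)\hat G(x,j)$.
\end{theorem}

\paragraph{\bf Notation and conventions}
When the weights are random, $\E$ averages over them too. For electrical networks we refer to \cite{LP}. Let $A_w$ denote an inverse Gaussian variable, with density $\sqrt{w/(2\pi y^3)}\,e^{-w(y-1)^2/(2y)}$. It satisfies
$$\E A_w^t=\E A_w^{1-t},\qquad \E A_w^{-1}=1+1/w,\qquad \E e^{-tA_w}=e^{w-\sqrt{w^2+2wt}},$$
and $A_w\to0$ in probability as $w\to0$. We put
\begin{equation}\label{phi}
\phi(w)=\E\sqrt{A_w}=\sqrt{\frac w{2\pi}}\int_\R e^{-w(\cosh v-1)}dv .
\end{equation}

We use three consequences of the above throughout. First, let $U'=\{x\}$ in Theorem \ref{thm:schur}, and call the resulting pinning $\omega_x$ the \emph{effective pinning} of $x$. Then
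\begin{equation}\label{IG}
G(x,x)=\psi_x/\omega_x,\qquad\text{and, given }H_{UU},\quad\psi_x\sim A_{\omega_x}.
\end{equation}
In particular $\E\psi_x=1$. Second, since $\psi_U=G^U(\eta_U+W_{UU'}\psi_{U'})$ for any $U$,
\begin{equation}\label{mart}
\E[\psi_U\mid H_{UU}]\ \text{ is the field of the network with $U'$ merged into }\partial .
\end{equation}
Third, the change of variables $H_{ii}=(\eta_i+\sum_jW_{ij}\psi_j)/\psi_i$ shows that $u=\log\psi$ has the density of \cite{DSZ,ST},
\begin{equation}\label{dens}
(2\pi)^{-|\La|/2}\,e^{-\sum_iu_i}\,e^{-\sum_{e=\{i,j\}}W_e(\cosh(u_i-u_j)-1)}\sqrt{\det L}.
\end{equation}
Here the sum includes the edges to $\partial$, and $L=(\psi_iH_{ij}\psi_j)_{i,j\in\La}$ is the Laplacian of the conductances $W_e\psi_i\psi_j$, grounded at $\partial$.

Theorem \ref{thm:crit} rests on the following bound on the fluctuations of the field.

\begin{theorem}\label{thm:fluct}
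Let the $W_e$ be independent $\mathrm{Gamma}(a_e,1)$ variables and let $p\ge2$. If $\kappa:=(2p-1)R+(p-1)R'/2<1$, then for all $n$ and $x\in V_n$,
$$\E\big[(\psi^{(n)}_x)^{-p}\big]=\E\big[(\psi^{(n)}_x)^{p+1}\big]\le(1-\kappa)^{-p/2}.$$
\end{theorem}

On $\Z^d$, $d\ge3$, with weights at least $a$, this covers all $2\le p\le a$. The induction of \cite{DST} reaches moments of order $a^{1/8}$.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Take $p=2$. By Fatou's lemma $\E[(\psi_x^{(\infty)})^{-2}]<\infty$, so $\psi_x^{(\infty)}>0$ a.s., and Theorem \ref{thm:rep} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $g_d$ be the Green function of simple random walk on $\Z^d$, and let $a_e\ge a$. By Rayleigh's principle $R\le g_3(0,0)/(6a)$, where $g_3(0,0)<1.5164$ \cite{Wa}. Since $g_d(i,i)-g_d(i,j)=1$ for $i\sim j$, we also have $R'\le1/(da)$. Hence $3R+R'/2\le(0.7582+1/6)/a<0.925/a$.

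(ii) On a transient quasi-transitive graph the resistances to infinity take finitely many values, so $R<1/4$ for large $a$. On a recurrent graph the ERRW is recurrent by \cite[Theorem 4]{Po}.
\end{proof}

\subsection{Organization of the paper}
Section \ref{sec:ward} proves Theorem \ref{thm:fluct}. Section \ref{sec:lower} gives the lower bound in Theorem \ref{thm:asym}. For the upper bound we cut $\Z^d$ into parallel sheets: Section \ref{sec:sheet} studies one sheet, and Section \ref{sec:ind} assembles the sheets into a directed polymer. Section \ref{sec:2d} proves Theorem \ref{thm:2d} and is independent of Sections \ref{sec:ward}--\ref{sec:ind}.

\section{Ward identities and proof of Theorem \ref{thm:fluct}}\label{sec:ward}

As in \cite{DSZ,DST}, we combine Ward identities with Thomson's principle. The idea of adding a Gaussian free field and then integrating out $W$ is taken from \cite{DST}. Moments of $\psi$ were also related to resistances by Rapenne \cite{Ra}, on trees. The new point is to work with $\psi^{-1}$ and the free field: the resulting inequalities have the same degree on both sides, so no induction on scales is needed.

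Fix $n$ and let $\La=V_n$. To make all moments finite, join each $x\in\La$ to $\partial$ by an auxiliary edge of deterministic weight $\eps>0$. Let $\Rc_{xy}$ be the effective resistance for the conductances $W_e\psi_i\psi_j$, auxiliary edges included. By \eqref{IG},
\begin{equation}\label{res}
\Rc_{x\partial}=L^{-1}(x,x)=\frac1{\omega_x\psi_x}.
\end{equation}
Given $(W,u)$, let $s$ be a centred Gaussian vector with covariance $L^{-1}$, and set $s_\partial=0$. Then $s_x-s_y$ has conditional variance $\Rc_{xy}$. Since $\omega_x\ge\eps$, the variables $\psi_x^{-1}$, $\Rc_{xy}$ and $s_x$ have moments of all orders.

\begin{lemma}\label{lem:ward}
For $p\ge2$,
\begin{align*}
\E\psi_x^{-p}&=\E\psi_x^{2-p}+(2p-1)\,\E[\psi_x^{2-p}\Rc_{x\partial}],\\
\E|s_x-s_y|^p&=(p-1)\,\E[|s_x-s_y|^{p-2}\Rc_{xy}].
\end{align*}
\end{lemma}
\begin{proof}
Integrating the derivative of $y^{1/2-p}e^{-w(y+1/y)/2}$ over $(0,\infty)$ gives
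$$\E A_w^{-p}=\E A_w^{2-p}+(2p-1)w^{-1}\E A_w^{1-p}.$$
With \eqref{IG} and \eqref{res} this is the first identity. The second is Gaussian integration by parts.
\end{proof}

In the rest of this section $e=\{i,j\}$ ranges over the original edges, and
$$Q_e=\tfrac12\big(\psi_i^{-2}+\psi_j^{-2}+(s_i-s_j)^2\big).$$

\begin{lemma}\label{lem:avg}
Let $x,y\in\La\cup\{\partial\}$, and let $\theta$ be the unit current from $x$ to $y$ for the conductances $a_e$. Then
$$\E[\Rc_{xy}\mid u,s]\le\sum_e\frac{\theta_e^2}{a_e}\,Q_e .$$
\end{lemma}
\begin{proof}
Multiply \eqref{dens} by the Gaussian density of $s$ and by the Gamma densities. The conditional density of $W$ given $(u,s)$ is then proportional to
$$\det L\ \prod_eW_e^{a_e-1}e^{-B_eW_e},$$
where
$$B_e=\cosh(u_i-u_j)+\tfrac12\psi_i\psi_j(s_i-s_j)^2=\psi_i\psi_jQ_e.$$
By Kirchhoff's formulas, $\det L$ is a sum over spanning trees, and $\Rc_{xy}\det L$ is a sum over spanning forests of two trees separating $x$ from $y$. Both are affine in each $W_e$. Integrating them against the product of the Gamma laws with shape $a_e$ and rate $B_e$ therefore replaces $W_e$ by $a_e/B_e$. So $\E[\Rc_{xy}\mid u,s]$ is exactly the effective resistance when $e$ has conductance $a_e/Q_e$ and the auxiliary edges are unchanged. Now apply Thomson's principle with the flow $\theta$.
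\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fluct}]
Let $b=\max_e\|Q_e\|_{p/2}<\infty$. If $Y\ge0$ is a function of $(u,s)$, then Lemma \ref{lem:avg} and H\"older's inequality give
$$\E[Y^{p-2}\Rc_{xy}]\le\|Y\|_p^{p-2}\,b\,R_n(x,y).$$
Inserting this in Lemma \ref{lem:ward}, we obtain for every vertex $x$ and every edge $\{i,j\}$
$$\|\psi_x^{-1}\|_p^2\le1+(2p-1)Rb,\qquad\|s_i-s_j\|_p^2\le(p-1)R'b.$$
By the definition of $Q_e$ it follows that $b\le1+\kappa b$. Hence $b\le(1-\kappa)^{-1}$, and $\|\psi_x^{-1}\|_p^2\le1+\kappa b\le(1-\kappa)^{-1}$. As $\eps\to0$ the density \eqref{dens} converges pointwise, so Fatou's lemma removes the auxiliary edges. The two moments in the statement are equal by \eqref{IG}.
\end{proof}

\section{Lower bound on the critical weight}\label{sec:lower}

For $W\sim\mathrm{Gamma}(a,1)$ put $\Phi(a)=\E\phi(W)$. By \eqref{phi},
$$\Phi(a)=\frac{\Gamma(a+1/2)}{\sqrt{2\pi}\,\Gamma(a)}\int_\R(\cosh v)^{-a-1/2}dv .$$
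So $\Phi(a)\sim c_*a$ as $a\to0$, where
\begin{equation}\label{cstar}
c_*=\int_0^\infty\phi(w)e^{-w}\frac{dw}w=\frac1{\sqrt2}\int_\R\frac{dv}{\sqrt{\cosh v}}=\frac{\Gamma(1/4)^2}{2\sqrt\pi}.
\end{equation}
Theorem \ref{thm:asym} says that $2d\,a_c(d)\to1/c_*$. The lower bound follows from the next proposition. It refines the fractional moment estimates of \cite{DS,ST} (see also \cite{CZ}) by removing the factor due to the edges adjacent to a path.

\begin{proposition}\label{prop:rec}
If $(2d-1)\Phi(a)<1$, the ERRW on $\Z^d$ with constant weight $a$ is recurrent.
\end{proposition}
\begin{proof}
Let $\La=V_n$. For $x\in U\subset\La$, Schur's formula gives
$$(G^U\eta_U)_x=G^U(x,x)\Big(\eta_x+\sum_{y\in U\setminus x}W_{xy}\,(G^{U\setminus x}\eta_{U\setminus x})_y\Big).$$
Iterating it, we find
$$\omega_0=\sum_{(x_0,\dots,x_k)}W_{x_{k-1}x_k}\prod_{j=1}^{k-1}W_{x_{j-1}x_j}G^{\La_j}(x_j,x_j).$$
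The sum is over self-avoiding paths from $0$ stopped on leaving $\La$, and $\La_j=\La\setminus\{x_0,\dots,x_{j-1}\}$.

Condition on $W$ and on the restriction of $H$ to $\La_{j+1}$, which determine the factors of index larger than $j$. By Theorem \ref{thm:schur} and \eqref{IG}, $G^{\La_j}(x_j,x_j)$ then has the law of $A_\omega/\omega$ for some $\omega\ge W_{x_{j-1}x_j}$. Since $\phi(\omega)/\sqrt\omega$ is decreasing, the square root of the $j$th factor has conditional mean at most $\phi(W_{x_{j-1}x_j})$. Using this for $j=1,2,\dots$ in turn, and the subadditivity of the square root, we get
$$\E\sqrt{\omega_0}\le2d\sqrt a\sum_{k>n}\big((2d-1)\Phi(a)\big)^{k-1}\longrightarrow0 .$$
By \eqref{IG}, $\psi_0^{(n)}\to0$ in probability, and Theorem \ref{thm:rep} applies.
\end{proof}

\section{Estimates on one sheet}\label{sec:sheet}

Fix $\alpha>1/c_*$ and $h\in(0,1)$. In Sections \ref{sec:sheet} and \ref{sec:ind} constants may depend on $\alpha$ and $h$. We will write $\Z^d=\Z^m\times\Z^D$, and use the last $D$ directions only to pass from one copy of $\Z^m$ to the next.

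A \emph{sheet} is the following random network on the torus $\T=(\Z/M\Z)^m$, $M\ge3$, with origin $o$. The edges have $\mathrm{Gamma}(\alpha/(2m),1)$ weights. Each vertex $t$ carries $\mathrm{Gamma}(h/D,1)$ variables $\xi_{t,1},\dots,\xi_{t,D}$. All these variables are independent. The pinning at $t$ is $r\xi_t$, where $\xi_t=\sum_i\xi_{t,i}\sim\mathrm{Gamma}(h,1)$ and $r\in(0,1]$ is a parameter. The \emph{exit weights} from $x\in\T$ are
$$\Xi_i(x)=r\sum_tG(x,t)\xi_{t,i},\qquad 1\le i\le D.$$
Write $\Xi_i=\Xi_i(o)$. Then $\sum_i\Xi_i=\psi_o$, and $\E\,\Xi_i=1/D$ by symmetry.

\begin{proposition}\label{prop:sheet}
There are $r,q\in(0,1)$ such that, for all large $m$ and $D$, uniformly in $M$,
$$\E\sum_i\Xi_i^{1+q}\le\frac34,\qquad\E\Big(\sum_i\Xi_i\Big)^{1+q}\le16 .$$
\end{proposition}

\subsection{The limiting tree}
The assumption $\alpha c_*>1$ enters only through the next lemma, where it is essential that $\delta$ does not depend on $r$. The proof follows the ideas of Lyons and Pemantle \cite{LPe} and of Basdevant and Singh \cite{BS}.

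\begin{lemma}\label{lem:tree}
For every $\eps>0$ there is $\delta>0$ such that, for every $r\in(0,1]$, we have $\Pb(\omega_o<\delta)\le8\eps$ for all $m\ge m_0(\eps,r)$ and all $M$.
\end{lemma}
\begin{proof}
Let $\mu(dw)=\alpha w^{-1}e^{-w}dw$. For $\tau>0$, consider the Galton--Watson tree in which the weights of the edges from a vertex to its children form a Poisson process with intensity $\mu|_{(\tau,\infty)}$. Give its vertices independent pinnings distributed as $r\xi_o$. Let $\omega^{[n]}$ be the effective pinning of the root in the network formed by generations $0,\dots,n$, and let $f_n(\ell)=\E e^{-\ell\omega^{[n]}}$. Note that $f_0(\ell)<1$ for $\ell>0$.

{\bf(i)} \emph{A recursion.} Apply Theorem \ref{thm:schur} and \eqref{IG} to the subtrees of the children $j$ of the root, which are attached by weights $w_j$. This gives, in law,
$$\omega^{[n+1]}=r\xi_o+\sum_j\frac{w_j\omega_j}{w_j+\omega_j}A_{w_j+\omega_j},$$
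where the $\omega_j$ are independent copies of $\omega^{[n]}$ and the inverse Gaussian variables are conditionally independent. Given $w_j=w$ and $\omega_j=\omega$, the Laplace transform of the $j$th term at $\ell$ is
\begin{equation}\label{kernel}
\exp\Big(w+\omega-\sqrt{(w+\omega)^2+2\ell w\omega}\Big)=\exp\Big(-w\ell+y-\sqrt{y^2-c^2}\Big),
\end{equation}
with $y=\omega+w(1+\ell)$ and $c^2=w^2(\ell^2+2\ell)$. The right side is a power series in $1/y$ with nonnegative coefficients, and equals $1$ at $\omega=0$. It is thus completely monotone in $\omega$, and equals $\E e^{-\omega\ell'}$ for a random variable $\ell'=\ell'(\ell,w)\ge0$. Taking $\omega=t/\ell$ in \eqref{kernel} shows that $\ell'/\ell\to A_w$ in law as $\ell\to\infty$.

Give the root the mark $\ell$, and generate marks $\ell_v$ down the tree by the rule $\ell\mapsto\ell'$, independently along the edges. Dropping the pinning terms and iterating, we obtain
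\begin{equation}\label{rec}
f_{n+k}(\ell)\le\E\prod_{|v|=k}f_n(\ell_v).
\end{equation}

{\bf(ii)} \emph{A supercritical branching process.} By \eqref{cstar} we can fix $\tau_0$ with $\rho:=\int_{\tau_0}^\infty\phi\,d\mu>1$. In the tree with $\tau=\tau_0$, attach an independent $A_w$ to each edge of weight $w$. Under the probability measure $\rho^{-1}e^{y/2}\,\Pb(\log A_w\in dy)\,\mu(dw)$ on $\{w>\tau_0\}$, the variable $y$ is symmetric with finite variance. Let $S_k$ be the random walk with these steps. The mean number of vertices of generation $k$ for which the product of the $A_w$ along the branch exceeds $1$ is
$$\rho^k\,\E[e^{-S_k/2};S_k>0]\ge\rho^ke^{-\sqrt k/2}\,\Pb(0<S_k\le\sqrt k).$$
Fix $k$ so that this exceeds $1$. As $\ell\to\infty$, the ratio $\ell_v/\ell$ converges in law to this product. By Fatou's lemma there is $\ell_0>0$ such that, when the root has mark $\ell_0$, the number of $v$ with $|v|=k$ and $\ell_v\ge\ell_0$ has mean larger than $1$. Let $g$ be the generating function of this number, and fix $z<1$ larger than the smallest fixed point of $g$ in $[0,1]$.

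For any $\tau\le\tau_0$ and any $r$, \eqref{rec} gives $f_{n+k}(\ell_0)\le g(f_n(\ell_0))$. As $f_0(\ell_0)<1$, there is $n=n(r)$ with $f_n(\ell_0)\le z$. One more step of \eqref{rec} gives
$$f_{n+1}(\ell)\le\exp\Big(-(1-z)\int_\tau^\infty\Pb\big(\ell'(\ell,w)\ge\ell_0\big)\,\mu(dw)\Big).$$
Since $\mu$ has infinite mass, we can choose $\tau$ and then $\ell$, both independent of $r$, so that the right side is at most $\eps$. Then $\Pb(\omega^{[n+1]}<1/\ell)\le e\eps$.

{\bf(iii)} \emph{Transfer to the torus.} Explore $\T$ from $o$, breadth first and for $n+1$ generations, following the edges of weight larger than $\tau$ that lead to new vertices. The density of an edge weight, multiplied by $2m$, converges in $L^1(\tau,\infty)$ to that of $\mu$. The number of vertices found is tight, so each of them examines $2m-O(1)$ fresh edges. The explored subtree therefore converges in total variation to the first $n+1$ generations of our tree, uniformly in $M$.

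Let $f(y)=(1-y/\delta')_+$ with $\delta'=\eps/(1+\ell)$. For $\omega\ge1/\ell$ we have $\E f(A_\omega)\le\delta'\E A_\omega^{-1}\le\eps$. Given the weights, delete all torus edges outside the subtree. Theorem \ref{thm:mono} and \eqref{IG} yield $\E f(\psi_o)\le(e+1)\eps+o(1)$ as $m\to\infty$. Finally choose $\delta$ such that $\E f(A_\omega)\ge1/2$ for $\omega<\delta$. Then $\Pb(\omega_o<\delta)\le2\E f(\psi_o)$, and $2(e+1)<8$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sheet}}
Let $\lambda_t=r\xi_tG(o,t)$, so that $\sum_t\lambda_t=\psi_o$. Define a law $\tilde\Pb$ on sheets with a marked vertex $T$ by $\tilde\E F(T)=\E\sum_t\lambda_tF(t)$. We first show that there is $K$ such that, for every $r$ and all $m\ge m_0(r)$,
\begin{equation}\label{small}
\tilde\Pb(\lambda_T>rK^2)\le2^{-12}.
\end{equation}

Call $t$ \emph{bad} if $\xi_t>K$ or $G(t,t)>K$. Since $G$ is positive definite, $\lambda_T\le rK^2$ unless $o$ or $T$ is bad. By \eqref{IG}, the pair $(\xi_o,\omega_o)$ has the same law under $\tilde\Pb$ as under $\Pb$, and $\tilde\E[G(o,o)\mid\omega_o]=\omega_o^{-1}+\omega_o^{-2}$. Hence
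$$\tilde\Pb(o\text{ bad})\le\Pb(\xi_o>K)+\Pb(\omega_o<\delta)+(\delta^{-1}+\delta^{-2})/K.$$
By Lemma \ref{lem:tree}, a choice of $K$ independent of $r$ makes this as small as we wish for large $m$. Next, $r\xi_o\xi_tG(o,t)$ is symmetric in $o$ and $t$, so translation invariance gives $\tilde\E[\xi_o;T\text{ bad}]=\tilde\E[\xi_o;o\text{ bad}]$. Thus for every $\gamma>0$,
$$\tilde\Pb(T\text{ bad})\le\Pb(\xi_o<\gamma)+\gamma^{-1}\|\xi_o\|_2\,\tilde\Pb(o\text{ bad})^{1/2}.$$
Choosing $\gamma$ and then $K$ proves \eqref{small}.

We also need a crude moment bound. Delete all torus edges and use Theorem \ref{thm:mono} and Jensen's inequality. For $0<q'\le h/2$ this gives
$$\tilde\E\psi_o^{q'}=\E\psi_o^{1+q'}\le\E A_{r\xi_o}^{-q'}\le\E\Big(1+\frac1{r\xi_o}\Big)^{q'}\le(C_0/r)^{q'},$$
where $C_0<\infty$ depends only on $h$.

Define $q$ by $r^q=1/8$, and fix $r$ so small that $q\le h/4$, $K^{2q}\le2$ and $C_0^q\le2$. Then $\E\psi_o^{1+q}\le16$, which is the second claim. Since $\lambda_T\le\psi_o$, \eqref{small} and the Cauchy--Schwarz inequality give
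$$\E\sum_t\lambda_t^{1+q}=\tilde\E\lambda_T^q\le(rK^2)^q+2^{-6}(C_0/r)^q\le\frac12 .$$

It remains to pass from $\lambda$ to $\Xi$. We have $\Xi_i=\sum_t\lambda_t\Delta_{t,i}$ with $\Delta_{t,i}=\xi_{t,i}/\xi_t$. The Dirichlet vectors $\Delta_t$ are independent of each other and of $\lambda$, and their entries have mean $1/D$. By subadditivity and concavity of $y\mapsto y^q$,
$$\E\sum_i\Xi_i^{1+q}\le\E\sum_{t,i}\lambda_t\Delta_{t,i}\Big(\lambda_t^q+\Big(\sum_{t'\ne t}\lambda_{t'}\Delta_{t',i}\Big)^q\Big)\le\frac12+16D^{-q}.$$
This is at most $3/4$ for large $D$.\qed

\section{Inductive argument and proof of Theorem \ref{thm:asym}}\label{sec:ind}

Let $r,q$ be as in Proposition \ref{prop:sheet}, and $\N=\{0,1,\dots\}$. Let $(\Xi^v)_{v\in\N^D}$ be independent copies of $\Xi$. For $N\ge1$ define the partition functions of a directed polymer by
$$Z_v=1\quad\text{if }|v|_1=N,\qquad Z_v=\sum_{i=1}^D\Xi^v_iZ_{v+e_i}\quad\text{if }|v|_1<N.$$

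\subsection{Comparison with the polymer}
The polymer interpretation of $\psi$, and the use of Theorem \ref{thm:mono} to compare $\Z^d$ with a stack of slabs, appear in the work of Berger, Legrand, Poudevigne and Sabot \cite{BLPS}.

\begin{lemma}\label{lem:comp}
Consider $\Z^{m+D}$ with constant weight $a\ge\max(\alpha/(2m),h/D)$. If $n\ge1$, $M\ge2n+3$ and $N>nD$, then $\E(\psi_0^{(n)})^{1+q}\le\E Z_0^{1+q}$.
\end{lemma}
\begin{proof}
Give each torus $\T\times\{v\}$, $v\in\N^D$, independent edge weights and variables $\xi^v_{t,i}$ as in a sheet. Instead of pinning $(t,v)$, join it to $(t,v+e_i)$ with weight $r\xi^v_{t,i}$ for each $i$. Call $\{|v|_1=k\}$ layer $k$. Let $\mathcal N_k$ be the network formed by layers $k,\dots,N$, with layer $N$ merged into $\partial$, and let $\psi^k$ be its field.

In the network on $V_n$, delete the edges leaving $\Z^m\times\N^D$. Lower the remaining weights so that they have the laws used in $\mathcal N_0$, which is possible by the additivity of Gamma variables. By Theorem \ref{thm:mono}, $\E\psi_0^{1+q}$ does not decrease. The part containing the origin is now distributed as $\mathcal N_0$ with everything outside $[-n,n]^m\times[0,n]^D$ merged into $\partial$. By \eqref{mart}, $\E(\psi_0^{(n)})^{1+q}\le\E(\psi^0_{(o,0)})^{1+q}$.

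For $\lambda\ge0$ supported on layer $k$, put $\bar\lambda_v=\sum_t\lambda_{t,v}$. It suffices to prove, by downward induction on $k$, that
\begin{equation}\label{ind}
\E\langle\lambda,\psi^k\rangle^{1+q}\le F_k(\bar\lambda):=\E\Big(\sum_{|v|_1=k}\bar\lambda_vZ_v\Big)^{1+q}.
\end{equation}
For $k=N$ the field equals $1$ and there is nothing to prove.

Let $k<N$ and let $U$ be layer $k$ of $\mathcal N_k$. By Theorem \ref{thm:schur}, the blocks of $H_{UU}$, together with the weights of the edges meeting $U$, form independent sheets. They are independent of the weights of $\mathcal N_{k+1}$. Solving for $\psi^k_U$ gives $\langle\lambda,\psi^k\rangle=\langle\lambda',\psi^k\rangle$, where $\lambda'\ge0$ is supported on layer $k+1$, is determined by these sheets, and satisfies
$$\bar\lambda'_{v'}=\sum_{v,i:\ v+e_i=v'}\ \sum_{x\in\T}\lambda_{x,v}\,\Xi^v_i(x).$$
Given $H_{UU}$ and all weights, the field outside $U$ is that of a network whose weights dominate those of $\mathcal N_{k+1}$. By Theorem \ref{thm:mono} and the induction hypothesis, the left side of \eqref{ind} is at most $\E F_{k+1}(\bar\lambda')$.

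The function $F_{k+1}$ is convex, the sheets are independent, and each vector $\Xi^v(x)$ has the law of $\Xi$. Applying Jensen's inequality to one sheet at a time, we may therefore replace $\sum_x\lambda_{x,v}\Xi^v(x)$ by $\bar\lambda_v\Xi^v$. The resulting upper bound is $F_k(\bar\lambda)$.
\end{proof}

\subsection{Moments of the polymer}
We use the standard size-biasing method; see Birkner \cite{Bi}.

\begin{lemma}\label{lem:poly}
For all large $m$ and $D$, we have $\E Z_0^{1+q}\le128$ for all $M$ and $N$.
\end{lemma}
\begin{proof}
Let $\pi_k$ be the largest atom of a sum of $k$ independent uniform steps in $\{e_1,\dots,e_D\}$. We claim that $\sigma:=\sum_{k\ge1}\pi_k^q\to0$ as $D\to\infty$. Clearly $\pi_k\le1/D$. Fix $D_0$ with $q(D_0-1)>2$, and split the directions into $D_0$ groups of nearly equal size. Stirling's formula for the multinomial law of the group counts gives $\pi_k\le C(D_0)k^{-(D_0-1)/2}$ for all $D\ge D_0$. The claim follows by dominated convergence. Take $D$ so large that $\sigma\le1/128$.

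Weight each pair formed by an environment and a directed path $\gamma_0=0$, $\gamma_{j+1}=\gamma_j+e_{I_j}$, by $\prod_{j<N}\Xi^{\gamma_j}_{I_j}$. This defines a probability $\hat\Pb$ with $\E Z_0^{1+q}=\hat\E Z_0^q$. Under $\hat\Pb$ the pairs $(\Xi^{\gamma_j},I_j)$ are i.i.d., and the vectors off the path keep their original law. By Proposition \ref{prop:sheet},
$$\hat\E(\Xi^{\gamma_j}_{I_j})^q\le3/4,\qquad\hat\E|\Xi^{\gamma_j}|_1^q\le16 .$$

Let $Y_j$ be the conditional mean of $Z_{\gamma_j}$ given these pairs. It is obtained by replacing every weight off the path by $1/D$, so it depends only on the pairs of index at least $j$. A path from $\gamma_j$ either steps to $\gamma_{j+1}$, or steps elsewhere and then first meets $\gamma$ again after $k\ge1$ more steps, or never meets it again. Thus $Y_N=1$ and
$$Y_j\le\Xi^{\gamma_j}_{I_j}Y_{j+1}+|\Xi^{\gamma_j}|_1\Big(1+\sum_{k=1}^{N-j-1}\pi_kY_{j+1+k}\Big).$$
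Take $q$th powers and use subadditivity and independence. The finite number $y=\max_j\hat\E Y_j^q$ satisfies $y\le\frac34y+16+16\sigma y$, so $y\le128$. By Jensen's inequality $\hat\E Z_0^q\le y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Given $d$, let $m=\lfloor\alpha d/(\alpha+2h)\rfloor$, $D=d-m$ and $a=\max(\alpha/(2m),h/D)$. Then $2da\to\alpha+2h$. For large $d$, Lemmas \ref{lem:comp} and \ref{lem:poly} show that the martingale $\psi_0^{(n)}$ is bounded in $L^{1+q}$. Its limit has mean $1$, so the walk is transient with positive probability, and $a_c(d)\le a$. Letting $\alpha\downarrow1/c_*$ and $h\downarrow0$ gives $\limsup2d\,a_c(d)\le1/c_*$. Proposition \ref{prop:rec} gives the matching lower bound.
\end{proof}

\section{Proof of Theorem \ref{thm:2d}}\label{sec:2d}

The scheme is borrowed from percolation: a derivative formula shows that large annuli are hard to cross, and a finite-size criterion turns this into exponential decay.

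\subsection{A derivative formula}
The change of variables in the next proof is a form of the one behind Poudevigne's coupling \cite{Po}.

\begin{lemma}\label{lem:der}
In a network, let $x\in\La$, and let $\theta$ be the unit current from $x$ to $\partial$ for the conductances $W_{ij}\psi_i\psi_j$. For each edge $e\subset\La$ of positive weight there is a variable $\chi_e$, distributed as the square of a standard Gaussian, such that
$$W_e\frac{\partial}{\partial W_e}\E\sqrt{\psi_x}\ge\frac1{18}\,\E\Big[\sqrt{\psi_x}\,\frac{\theta_e^2}{\zeta_e}\Big],\qquad\zeta_e=1+4W_e+\chi_e .$$
Moreover, merging two vertices does not decrease $\E\sqrt{\psi_x}$.
\end{lemma}
\begin{proof}
Write $e=\{1,2\}$, and condition on $H_{UU}$ with $U=\La\setminus e$, whose law does not depend on $W_e$. We obtain a network on $e$ with weight $w=W_e+\mathrm{const}\ge W_e$ and with pinnings that we call $\eta_1,\eta_2$. There are $\lambda_0,\lambda_1,\lambda_2\ge0$, determined by $H_{UU}$, such that
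$$\psi_x=\lambda_0+\lambda_1\psi_1+\lambda_2\psi_2,\qquad G(i,x)=\lambda_1G(i,1)+\lambda_2G(i,2)\quad(i\in e).$$
Set $\bar\eta=\eta_1+\eta_2$, $S=\eta_1\psi_1+\eta_2\psi_2$, $v=u_1-u_2$, and
$$K=w+\frac{\eta_1\eta_2}S,\qquad P(v)=\frac{\eta_1e^{v/2}+\eta_2e^{-v/2}}{\bar\eta},\qquad k(v)=\sqrt{\frac K{2\pi}}\,e^{-K(\cosh v-1)}.$$
Then $\psi_{1,2}=Se^{\pm v/2}/(\bar\eta P)$, and the two-point network has $\det L=\psi_1\psi_2KS$. By \eqref{dens}, the density of $(S,v)$ is
\begin{equation}\label{Sv}
\frac{\bar\eta}{\sqrt{2\pi S^3}}\,e^{-(S-\bar\eta)^2/(2S)}\ k(v)P(v).
\end{equation}
The even part of $P$ is $\cosh(v/2)$. Hence $\int kP\,dv=1$, and $\chi_e=4K\sinh^2(v/2)$ has the stated law. In particular the law of $S$ does not depend on $W_e$.

The current has potential $L^{-1}(\cdot,x)$. Since $\det G_{ee}=\psi_1\psi_2/(KS)$, we find
\begin{align*}
\theta_e&=W_e\,\frac{\psi_2G(1,x)-\psi_1G(2,x)}{\psi_x}\\
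&=\frac{W_e}K\,\frac{(\lambda_1\eta_2-\lambda_2\eta_1)\psi_1\psi_2}{S\psi_x}=\frac{W_e}K\,(\log\psi_x)',
\end{align*}
where primes denote derivatives in $v$ at fixed $S$. The conditional mean of $\sqrt{\psi_x}$ given $S$ is $\int kg\,dv$, with $g=P\sqrt{\psi_x}$. This $g$ is the geometric mean of $P$ and $P\psi_x$, which both solve $y''=y/4$. Therefore
$$g/4-g''=\frac g4\big((\log\psi_x)'\big)^2=\frac g4\Big(\frac{K\theta_e}{W_e}\Big)^2 .$$

Put $z=2\sqrt K\cosh(v/2)$, so that $z^2=4K+\chi_e$, and let
$$J(v)=\frac{2e^{2K}}{\sqrt{2\pi K}}\int_z^\infty(y-z)e^{-y^2/2}dy=\frac{2k(v)}K\int_0^\infty te^{-zt-t^2/2}dt .$$
From $z''=z/4$ and $(z')^2=K\sinh^2(v/2)$ we get
$$J/4-J''=\Big(\frac1{2K}-(\cosh v-1)\Big)k=\partial_Kk .$$
Restricting the last integral to $t\le(1+z^2)^{-1/2}$ gives $J\ge2k/(9K(1+z^2))$. Two integrations by parts yield
$$W_e\,\partial_K\!\int kg\,dv=W_e\int J\,(g/4-g'')\,dv\ge\frac1{18}\int kg\,\frac{K\theta_e^2}{W_e(1+4K+\chi_e)}\,dv .$$
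As $K\ge W_e$, the last fraction is at least $\theta_e^2/\zeta_e$. Averaging, with Fatou's lemma, proves the inequality.

As $W_e\to\infty$, \eqref{Sv} shows that $\psi_1$ and $\psi_2$ tend to $S/\bar\eta\sim A_{\bar\eta}$, which is the field when $1$ and $2$ are merged. So the last assertion follows from Theorem \ref{thm:mono}, or from \eqref{mart} if one of the vertices is $\partial$.
\end{proof}

\subsection{Crossing an annulus}
Give $\Z^2$ independent $\mathrm{Gamma}(a,1)$ weights. For $0\le n<N$, take the network on $V_N$ and merge $V_n$ into a vertex $x$. Set
$$F(n,N)=\E\sqrt{\psi_x}=\E\phi(\omega_x)\le1 .$$
By Lemma \ref{lem:der}, $F$ is nondecreasing in $n$ and nonincreasing in $N$.

\begin{lemma}\label{lem:ann}
$F(n,4n)\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Let $f$ equal $1$ on $V_{2n}$ and $0$ on $\{|i|_\infty\ge3n\}$, and be affine in $|i|_\infty$ in between. In dimension two, $\sum_e(\nabla_ef)^2$ is bounded. All sums below run over the edges with $\nabla_ef\ne0$.

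Multiply all weights by $t\in[1,2]$, and let $\Theta=\sum_e\theta_e^2/\zeta_e$. By Lemma \ref{lem:der} and Theorem \ref{thm:mono}, $t\,\partial_t\E\sqrt{\psi_x}\ge\E[\sqrt{\psi_x}\,\Theta]/18$ for fixed $W$. Integrating over $t$ and $W$, we find $t=t_n\in[1,2]$ with $\E[\sqrt{\psi_x}\,\Theta]\le36$. We work at this $t$. By Theorem \ref{thm:mono} it suffices to show that $\E\sqrt{\psi_x}\to0$.

Since $\theta$ is a unit flow, $|\sum_e\theta_e\nabla_ef|=1$. Its energy is $1/(\omega_x\psi_x)$ by \eqref{IG}. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{cs}
1\le\Big(\Theta+\frac1{\omega_x\psi_x}\Big)\mathcal E,\qquad\mathcal E=\sum_{e=\{i,j\}}(\nabla_ef)^2\min(\zeta_e,\,tW_e\psi_i\psi_j).
\end{equation}
For an endpoint $i$ of such an edge, the box $i+V_{n-1}$ lies in $V_{4n}\setminus V_n$. By \eqref{mart} and Theorem \ref{thm:mono}, $\E\sqrt{\psi_i}$ is at most the value of $\E(\psi_0^{(n-1)})^{1/2}$ for the weights $2W$. This tends to $0$ by Theorem \ref{thm:rep}, because i.i.d.\ integrable conductances on $\Z^2$ are a.s.\ recurrent (by Dirichlet's principle). The $\zeta_e$ are uniformly integrable, so $\E\,\mathcal E\to0$.

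Let $\eps>0$. By \eqref{cs}, one of the events $\psi_x\le\eps$, $\omega_x\le\eps$, $\Theta\ge\eps^{-2}$, $\mathcal E\ge\eps^2/2$ occurs. The function $\phi$ is nondecreasing by Theorem \ref{thm:mono}, so
$$\E\sqrt{\psi_x}\le\sqrt\eps+\phi(\eps)+36\eps^2+\Pb(\mathcal E\ge\eps^2/2)^{1/2}.$$
Let $n\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{A finite-size criterion}
\begin{lemma}\label{lem:fs}
There is a universal constant $C$ such that, if $0\le n<n'$ and $N-k\ge2n'+1$, then
$$F(k,N)\le C\,\frac{(k+n+1)(N+1)}{(n+1)^2}\,F(n,n')^2 .$$
\end{lemma}
\begin{proof}
Let $U=V_N\setminus V_k$. Partition each of the squares $\{|y|_\infty=k\}$ and $\{|y|_\infty=N+1\}$ into pieces, each contained in a translate of $V_n$ centred on that square. This can be done so that the number of pairs $(I,I')$ of an inner and an outer piece is at most the prefactor in the statement. We have
$$\omega_x=\sum_{I,I'}\omega_{II'},\qquad\omega_{II'}=\langle W_{UI}1,\,G^UW_{UI'}1\rangle .$$
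Since $\phi(w)/w$ is decreasing, $\phi$ is subadditive. So it suffices to show that $\E\phi(\omega_{II'})\le F(n,n')^2$.

Let $I\subset y+V_n$ and $I'\subset y'+V_n$, with $y$ and $y'$ on the two squares. Take a very large box with free boundary, merge $I$ into a vertex $x'$, and merge $I'$ into $\partial$. In this network $H_{UU}$ has the same law as before, and $\omega_{x'}\ge\omega_{II'}$ because Green functions increase with the domain. Hence $\E\phi(\omega_{II'})\le\E\sqrt{\psi_{x'}}$.

Now merge $y+V_n$ into $x'$, merge $y'+V_n$ into $\partial$, and merge everything outside $y+V_{n'}$ and $y'+V_{n'}$ into one vertex $*$. This does not decrease $\E\sqrt{\psi_{x'}}$. As $|y-y'|_\infty\ge2n'+2$, we are left with two annuli that have independent weights and meet only at $*$. The density \eqref{dens} factorises, so $\psi_{x'}/\psi_*$ and $\psi_*$ are independent and are the fields of the two annuli. In the second annulus the two terminals are exchanged, which does not change the effective pinning. Thus $\E\sqrt{\psi_{x'}}=F(n,n')^2$ in the merged network.
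\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
Lemma \ref{lem:fs} gives, for a constant $C'$,
$$F(4n,16n)\le C'F(n,4n)^2,\qquad F(0,2N+1)\le C'(N+1)F(0,N)^2 .$$
By Lemma \ref{lem:ann} and the first inequality, there is $n_0$ such that $C'F(0,4n)\le C'F(n,4n)\le2^{-2^j}$ for all $n=4^jn_0$. So $b_N=2C'(N+1)F(0,N)$ is less than $1$ for some $N\ge1$. The second inequality reads $b_{2N+1}\le b_N^2$. Since $F(0,N)$ is nonincreasing, $F(0,N)=\E(\psi_0^{(N)})^{1/2}$ decays exponentially. By the Borel--Cantelli lemma, so does $\psi_0^{(N)}$ a.s.

By Theorem \ref{thm:schur} and \eqref{nu}, the density of $1/G^{(n)}(y,y)$ at $t$ is at most $(2\pi t)^{-1/2}$. Hence $\Pb(\hat G(y,y)>t)\le t^{-1/2}$, and $\hat G(y,y)$ a.s.\ grows at most polynomially in $|y|$. If $|y|_\infty=N+1$, the function $\hat G(\cdot,y)$ is annihilated by $H$ on $V_N$. With positive definiteness this gives
$$\hat G(0,y)\le\psi_0^{(N)}\max_{|z|_\infty=N+1}\hat G(z,y)\le\psi_0^{(N)}\max_{|z|_\infty=N+1}\hat G(z,z).$$
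The weights $W_e$ also grow at most polynomially. So the conductances $W_{ij}\hat G(0,i)\hat G(0,j)$ of Theorem \ref{thm:rep} decay exponentially a.s., and in particular they are summable.
\end{proof}

\end{document}
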